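\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{ntt}[thm]{}
\newtheorem{rem}[thm]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\tA}{\mathrm{A}}
\newcommand{\tD}{\mathrm{D}}
\newcommand{\tE}{\mathrm{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsl}{\mathfrak{sl}}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Ker}{Ker}
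\DeclareMathOperator{\cores}{cor}

\title{Decomposition of division algebras of degree $9$ and exponent $3$
into cyclic algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that over a perfect field of cohomological dimension at most $2$
every division algebra of degree $9$ and exponent $3$ is a tensor product
of two cyclic algebras of degree $3$.
With no restriction on the cohomological dimension, we show that such an
algebra decomposes over an extension of degree prime to $3$ if and only if
the group $\CH^2$ of its Severi--Brauer variety is torsion free.
The characteristic is assumed to be different from $2$ and $3$.
\end{abstract}

\section{Introduction}

A classical theorem of A.~A.~Albert says that a central division algebra of
degree $4$ and exponent $2$ is a tensor product of two quaternion algebras.
In higher degrees a division algebra of prime exponent may be
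\emph{indecomposable}, that is, not a tensor product of two algebras of
smaller degree. Examples were found by S.~Amitsur, L.~Rowen and
J.-P.~Tignol \cite{ART79} in degree $8$ and exponent $2$, and by
Tignol \cite{Ti87} in degree $p^2$ and exponent $p$ for every odd prime
$p$. A survey can be found in \cite{ABGV}.

For exponent $2$ this phenomenon disappears over fields of cohomological
dimension at most $2$. Over such fields, as B.~Kahn \cite{Kah90} proved,
every division algebra of exponent $2$ is a product of quaternion algebras.
D.~Barry \cite{Ba14} showed that the bound on the dimension is sharp.
Kahn's proof uses quadratic forms and does not apply to odd primes.
The corresponding problem for an odd prime $p$ is trivial over fields where
index and exponent coincide, but in general they do not coincide in
cohomological dimension $2$ (see \ref{exist}).
We solve the first case of this problem, that of degree $9$.

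Throughout the paper $k$ is a field of characteristic different from
$2$ and $3$.

\begin{thm}\label{cdtwo}
Assume that $k$ is perfect of cohomological dimension at most $2$.
Then every central division $k$-algebra of degree $9$ and exponent $3$ is
a tensor product of two cyclic algebras of degree $3$.
In particular, it is a crossed product with group $\zz/3\times\zz/3$.
\end{thm}

No roots of unity are required in $k$.

Over general fields an obstruction to decomposability was discovered by
N.~Karpenko \cite{Kar98}. If a division algebra of prime exponent
decomposes, then the Chow group of codimension $2$ cycles on its
Severi--Brauer variety has no torsion. This obstruction survives
extensions of degree prime to the exponent. Our second result says that,
up to such extensions, there is no other obstruction in degree $9$.

\begin{thm}\label{criterion}
Let $A$ be a central division $k$-algebra of degree $9$ and exponent $3$,
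and let $X$ be its Severi--Brauer variety. The following conditions are
equivalent:
\begin{itemize}
\item[(i)] the group $\CH^2(X)$ is torsion free;
\item[(ii)] there is a finite extension $L/k$ of degree prime to $3$ such
that $A_L$ is a tensor product of two cyclic algebras of degree $3$.
\end{itemize}
\end{thm}

To our knowledge, no result of either kind was known for an odd exponent.
We do not treat primes $p\geq 5$ or degrees greater than $9$,
because our method depends on the inclusion of $\SL_9/\mu_3$ in the split
group of type $\tE_8$.
An algebra $A$ as above comes from a torsor $\xi$ under $\SL_9/\mu_3$,
and twisting by $\xi$ gives a group $G_\xi$ of type $\tE_8$.
Both theorems are deduced from the following one.

\begin{thm}\label{split}
Let $\xi\in H^1(k,\SL_9/\mu_3)$, and let $A$ be the associated algebra of
degree $9$. If the group $G_\xi$ is split, then $A$ is a tensor product of
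two central simple $k$-algebras of degree $3$.
\end{thm}

Groups of type $\tE_8$ have been applied to algebras before.
P.~Gille \cite{Gi02} related the cyclicity of algebras of degree $5$ to
elements of order $5$ in the split group; cyclicity in that degree has
since been proved by P.~Belmans and M.~Van den Bergh \cite{BV26} by other
means. S.~Garibaldi \cite{Ga09} used the subgroup of type $\tD_8$ to study
involutions in degree $16$.
Our construction of subgroups of type $\tA_2$ is modelled on an idea of
G.~Harder \cite{Ha66}, who studied the three conjugates of a parabolic
subgroup defined over a cubic extension. We use the center of
$\SL_9/\mu_3$ in place of the Galois group. This produces two commuting
cubic subfields of $A$ over $k$ itself. After at most three quadratic
extensions we find a decomposition of $A$ which separates the two
subfields, and a transfer argument then gives a decomposition over $k$.

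Section~\ref{back} collects the results on cycles and torsors that we
quote. Section~\ref{roots} deals with subalgebras of type $\tA_2$ in the
split Lie algebra of type $\tE_8$. The groups $G_\xi$ and their Rost
invariants are studied in Section~\ref{groups}. The three theorems are
proved in Section~\ref{proofs}.

\section{Codimension $2$ cycles and the Rost invariant}\label{back}

This section contains only known results. We write $H^3(k)$ for
$H^3(k,\qq/\zz(2))$. Only its $3$-primary part will matter.

\begin{ntt}\label{peyre}
Let $A$ be a central simple $k$-algebra of degree $9$ with Severi--Brauer
variety $X$. By a theorem of E.~Peyre \cite{Pe95} there is an exact
sequence
$$
k^\times\longrightarrow \Ker\bigl(H^3(k)\to H^3(k(X))\bigr)
\longrightarrow \CH^2(X)_{\mathrm{tors}}\longrightarrow 0,
$$
in which the first map sends $\lambda$ to $(\lambda)\cup[A]$.
\end{ntt}

\begin{ntt}\label{karpenko}
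If a division algebra of prime exponent is decomposable, then the group
$\CH^2$ of its Severi--Brauer variety is torsion free
\cite[Prop.~5.3]{Kar98}.
\end{ntt}

\begin{ntt}\label{rost}
Let $G$ be an absolutely almost simple simply connected group over $k$.
The \emph{Rost invariant} $r_G\colon H^1(k,G)\to H^3(k)$ is a map of
pointed sets compatible with field extensions. We need three of its
properties. For the first two see Merkurjev's part of \cite{GMS}, and for
the third see \cite[Lemme~7]{Gi00}.
\begin{itemize}
\item[(i)] If $G'\to G$ is a homomorphism of such groups of Dynkin index
$1$, then $r_G$ restricts to $r_{G'}$. The index is $1$ for the
homomorphism given by an irreducible subsystem of a simply laced root
system.
\item[(ii)] For $G=\SL_1(A)$ one has $H^1(k,G)=k^\times/\Nrd(A^\times)$ and
$r_G(\lambda)=m\cdot(\lambda)\cup[A]$, where $m$ is an integer prime to the
exponent of $A$ and independent of $\lambda$.
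\item[(iii)] Let $z$ be a $1$-cocycle with values in $G$, and let
$\tau_z\colon H^1(k,{}_zG)\to H^1(k,G)$ be the twisting bijection. Then
$r_G(\tau_z(\eta))=r_{{}_zG}(\eta)+r_G(z)$.
\end{itemize}
\end{ntt}

From now on $G_0$ denotes the split group of type $\tE_8$.

\begin{ntt}[Chernousov's theorem]\label{chernousov}
A class in $H^1(k,G_0)$ with zero Rost invariant becomes trivial over a
finite extension of $k$ of degree prime to $3$ (see \cite{Ch10}).
\end{ntt}

\begin{ntt}[Gille's theorem]\label{gille}
Let $k$ be perfect of cohomological dimension at most $2$, and let $L/k$ be
a cyclic extension of degree $2$ or $3$. Then the map
$H^1(k,G_0)\to H^1(L,G_0)$ has trivial kernel
(see \cite[Th\'eor\`eme~11]{Gi01}).
\end{ntt}

\section{Root elements and subalgebras of type $\tA_2$}\label{roots}

In this section $k$ has characteristic $0$, and $\fg$ is the split Lie
algebra of type $\tE_8$ over $k$. Elements and subalgebras are defined over
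$k$ unless we say otherwise. The aim is Corollary~\ref{second}.

\begin{ntt}\label{rootel}
A \emph{root element} of $\fg$ is an element which is conjugate to a root
vector over an algebraic closure $\bar k$. A root element $x$ is nilpotent
and satisfies $[x,[x,\fg]]=kx$.

Include $x$ in an $\fsl_2$-triple $(x,h,y)$. The cocharacter defined by $h$
lies in a split maximal torus and is a coroot of it. Hence the eigenspaces
of $h$ form a grading
$$
\fg=\fg(-2)\oplus\fg(-1)\oplus\fg(0)\oplus\fg(1)\oplus\fg(2)
$$
with $\fg(2)=kx$, $\fg(-2)=ky$ and $\fg(0)=kh\oplus\fl$.
Here $\fl$ is split of type $\tE_7$ and commutes with $x$ and $y$. Its root
vectors are root vectors of $\fg$, and $\fg(1)$ is its irreducible module of
dimension $56$.
\end{ntt}

\begin{ntt}\label{three}
An element $x$ of a Lie algebra $\fa$ is \emph{extremal} if
$[x,[x,\fa]]\subset kx$. A Lie algebra generated by three extremal elements
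has dimension at most $8$ (see \cite[Sect.~5]{CSUW}).
\end{ntt}

\begin{ntt}\label{special}
We call a subalgebra $\fa\subset\fg$ \emph{special} if it is of type
$\tA_2$ and contains a root element $x$ of $\fg$. Such an algebra is
isotropic, hence quasi-split, so it splits over an extension of degree at
most $2$. Since $x$ is extremal, it is a matrix of rank $1$ in
$\fa_{\bar k}\cong\fsl_3$.
\end{ntt}

\begin{lem}\label{four}
Let $\fa_1$ and $\fa_2$ be commuting split special subalgebras. Then the
centralizer of $\fa_1\oplus\fa_2$ in $\fg$ is a direct sum
$\fa_3\oplus\fa_4$ of two ideals isomorphic to $\fsl_3(k)$.
\end{lem}

\begin{proof}
Let $\fs_i$ be a split Cartan subalgebra of $\fa_i$. As $\fg$ is split,
$\fs_1\oplus\fs_2$ lies in a split Cartan subalgebra $\ft$ of $\fg$.

Let $e\in\fa_i$ be a root vector for $\fs_i$, and let $h\in\fs_i$ be the
corresponding coroot. All nilpotent matrices of rank $1$ are conjugate, so
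$e$ is a root element of $\fg$. By \ref{rootel} the line $ke$ is the full
eigenspace of $h$ in $\fg$ for the eigenvalue $2$. It is therefore stable
under $\ft$, that is, it is a root space of $\fg$.

Thus $\fa_1$ and $\fa_2$ correspond to orthogonal subsystems of type
$\tA_2$. The roots of $\tE_8$ orthogonal to a subsystem $\tA_2$ form a
system $\tE_6$, and the roots of $\tE_6$ orthogonal to a subsystem $\tA_2$
form a system $\tA_2+\tA_2$. The centralizer is spanned by the root spaces
of this last system and by the $4$-dimensional orthogonal complement of
$\fs_1\oplus\fs_2$ in $\ft$. The lemma follows.
\end{proof}

\begin{lem}\label{vector}
Every vector of the $56$-dimensional module of a split simply connected
group $L$ of type $\tE_7$ is annihilated by an $L(k)$-conjugate of a root
vector.
\end{lem}

\begin{proof}
We use the standard reduction of a vector to normal form.
Let $V$ be an irreducible module of a split simply connected group $M$, whose
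highest weight $\omega$ is the fundamental weight attached to a simple root
$\alpha$. Write $V=V_0\oplus V_1\oplus\cdots$, where $V_j$ is the sum of the
weight spaces of those weights $\mu$ for which $\alpha$ has coefficient $j$
in $\omega-\mu$. Then $V_0$ is a line and $V_1=\fu V_0$, where $\fu$ is
spanned by the root spaces in which $\alpha$ has coefficient $-1$.

Let $v\neq0$. Since $M(k)$ is Zariski dense in $M$, some $M(k)$-conjugate of
$v$ has a nonzero component $v_0$. For this conjugate choose $u\in\fu$ with
$uv_0=-v_1$ and apply $\exp(u)$. We see that every vector is
$M(k)$-conjugate to one with $v_1=0$.

Under the derived group of the Levi subgroup defined by $\alpha$, the
decomposition $V=\bigoplus V_j$ takes the following forms:
\begin{align*}
\tE_7\supset\tE_6&: & 56&=1+27+27^*+1,\\
\tE_6\supset\tD_5&: & 27^*&=1+16+10,\\
\tD_5\supset\tD_4&: & 10&=1+8+1.
\end{align*}
Apply the reduction first to the given vector, then to its component in
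$27^*$, and then to its component in $10$. The group used at each step
preserves all summands obtained earlier. The resulting vector lies in a sum
of one-dimensional summands. Hence it is annihilated by the root vectors
of $\tD_4$.
\end{proof}

\begin{cor}\label{second}
The centralizer of a special subalgebra $\fa$ contains a root element
of $\fg$.
\end{cor}

\begin{proof}
Choose an $\fsl_2$-triple $(x,h,y)$ in $\fa$ such that $x$ is a root element
of $\fg$. We may identify $\fa_{\bar k}$ with $\fsl_3$ so that $x=E_{13}$
and $y=E_{31}$, where $E_{ij}$ are the matrix units. Then $\fa\cap\fg(1)$ is
a plane, spanned over $\bar k$ by $E_{12}$ and $E_{23}$. Since $k$ is
infinite, this plane contains a $k$-rational vector $v=aE_{12}+bE_{23}$ with
$ab\neq0$. We have
$$
[v,[y,v]]=-ab\,(E_{11}-2E_{22}+E_{33}),
$$
and this element has different eigenvalues on $E_{12}$ and $E_{23}$.
Therefore $x$, $y$ and $v$ generate $\fa$.

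By Lemma~\ref{vector} the algebra $\fl$ of \ref{rootel} contains a root
element commuting with $v$. This element also commutes with $x$ and $y$,
hence with $\fa$.
\end{proof}

\section{Algebras of degree $9$ and groups of type $\tE_8$}\label{groups}

We now define the groups $G_\xi$, compute how their Rost invariants vary,
and describe certain subgroups in the case of a division algebra.

\begin{ntt}\label{setup}
The subsystem $\tA_8$ of $\tE_8$ defines a subgroup
$H_0=\SL_9/\mu_3$ of $G_0$. Its center $Z=\mu_9/\mu_3$ is isomorphic to
$\mu_3$, and $H_0$ is the centralizer of $Z$ in $G_0$. Consider the central
extension
$$
1\longrightarrow Z\longrightarrow H_0\longrightarrow\PGL_9\longrightarrow1.
$$
Its boundary map sends an algebra $A$ of degree $9$ to $3[A]\in\Br(k)$.
Hence $A$ comes from a class $\xi\in H^1(k,H_0)$ if and only if its exponent
divides $3$. We call such a class a \emph{lift} of $A$. The group
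$H^1(k,Z)=k^\times/k^{\times3}$ acts transitively on the lifts of $A$. We
denote the action by $\xi\mapsto\lambda\cdot\xi$.

Twisting by a cocycle representing $\xi$ gives inclusions
$$
Z\subset H_\xi=\SL_1(A)/\mu_3\subset G_\xi.
$$
Since $G_0$ is its own automorphism group, $G_\xi$ is split if and only if
the image of $\xi$ in $H^1(k,G_0)$ is trivial. We write $r(\xi)$ for the
Rost invariant of this image.
\end{ntt}

\begin{lem}\label{generic}
A lift $\xi$ of $A$ is trivial over every splitting field of $A$.
In particular, $r(\xi)$ vanishes over the function field of the
Severi--Brauer variety of $A$.
\end{lem}

\begin{proof}
If $A$ is split, then $\xi$ comes from $H^1(k,Z)$. As $Z$ lies in a split
torus of $H_0$, the class $\xi$ is trivial by Hilbert's Theorem 90.
\end{proof}

\begin{lem}\label{twist}
Let $A$ have exponent $3$, and let $\xi$ be a lift of $A$. There is a sign
$\varepsilon$ such that for all $\lambda\in k^\times$
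$$
r(\lambda\cdot\xi)=r(\xi)+\varepsilon\,(\lambda)\cup[A].
$$
\end{lem}

\begin{proof}
By \ref{rost}(iii) the difference $r(\lambda\cdot\xi)-r(\xi)$ is the Rost
invariant of the image of $\lambda$ under $H^1(k,Z)\to H^1(k,G_\xi)$.
The class of $\lambda$ lifts to $H^1(k,\mu_9)=k^\times/k^{\times9}$, where
$\mu_9$ is the center of $\SL_1(A)$. So this image comes from the class of
$\lambda$ in $H^1(k,\SL_1(A))$. It remains to apply \ref{rost}(i) and (ii)
to the homomorphism $\SL_1(A)\to G_\xi$.
\end{proof}

\begin{ntt}\label{assume}
For the rest of the section assume that $k$ has characteristic $0$, that $A$
is a division algebra, and that $G=G_\xi$ is split. Put $H=H_\xi$. This
group is anisotropic, and all these assumptions are preserved by extensions
of degree prime to $3$.

The action of $Z\cong\mu_3$ defines a $\zz/3$-grading
$\fg=\fg_0\oplus\fg_1\oplus\fg_2$ of the Lie algebra of $G$. The component
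$\fg_0$ is the Lie algebra $\fh$ of $H$. We identify $\fh$ with the space of
elements of reduced trace zero in $A$, so that $A=k\oplus\fh$.
\end{ntt}

\begin{lem}\label{reductive}
Every connected $k$-subgroup of $G$ normalized by $Z$ is reductive.
\end{lem}

\begin{proof}
Suppose that its unipotent radical $U$ is nontrivial. By the Borel--Tits
theorem \cite[Prop.~3.1]{BT71} the normalizer of $U$ lies in a proper
parabolic $k$-subgroup $P$. In particular, $Z\subset P$. By Mostow's theorem
\cite{Mo56}, $Z$ lies in a Levi $k$-subgroup of $P$. The center of this Levi
subgroup contains a nontrivial split torus. This torus centralizes $Z$, so
it lies in the anisotropic group $H$, a contradiction.
\end{proof}

\begin{lem}\label{triple}
Let $x=x_0+x_1+x_2$, with $x_i\in\fg_i$, be a root element. Then the
subalgebra $\fa$ generated by $x_0$, $x_1$ and $x_2$ is special and stable
under $Z$.
\end{lem}

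\begin{proof}
Clearly $\fa$ is $Z$-stable and contains $x$. We have to determine its type.

Let $\sigma$ be a generator of $Z(\bar k)$. The algebra $\fa_{\bar k}$ is
generated by the root elements $x$, $\sigma x$ and $\sigma^2x$. Hence
$\dim\fa\leq8$ by \ref{three}. Moreover, $\fa$ is the Lie algebra of the
connected group $M$ generated by the three corresponding unipotent
one-parameter subgroups. The group $M$ is defined over $k$ and normalized by
$Z$. It is reductive by Lemma~\ref{reductive}. Being generated by unipotent
subgroups, it is semisimple.

By dimension, $\fa_{\bar k}$ has at most two simple ideals, and $\sigma$,
having order $3$, preserves each of them. Let $x'$ be a nonzero component of
$x$ in one of these ideals. By the Jacobson--Morozov theorem
$x'\in[x,[x,\fa_{\bar k}]]\subset\bar kx$. So $x$ lies in this ideal, and so
do $\sigma x$ and $\sigma^2x$. Thus $\fa_{\bar k}$ is simple, of type
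$\tA_1$ or $\tA_2$.

In the first case $\sigma$ acts on $M_{\bar k}$ as a semisimple inner
automorphism. Then $M\cap H$ has rank $1$, so it contains a one-dimensional
$k$-torus. This torus splits over an extension of degree at most $2$, over
which $H$ is still anisotropic. This is impossible, so $\fa$ has
type $\tA_2$.
\end{proof}

\section{Construction of the decomposition}\label{proofs}

We first prove Theorem~\ref{split}. We construct two special subalgebras
over $k$ and then, over an extension of $2$-power degree, a split maximal
torus normalized by $Z$. The fixed points of $Z$ on this torus define a
grading of $A$, which gives a decomposition over the extension. Finally, we
descend to $k$. The other two theorems are derived at the end of the
section.

\paragraph{\it Proof of Theorem \ref{split}}
If $A$ is not a division algebra, then $A=M_3(k)\otimes B$ with $B$ of
degree $3$. So let $A$ be a division algebra. Until \ref{charp} we assume
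that $k$ has characteristic $0$, and we use the notation of \ref{assume}.

\begin{ntt}\label{step1}
Since $\fg$ is split, it contains a root element. Lemma~\ref{triple} gives
a $Z$-stable special subalgebra $\fa_1$. The centralizer of $\fa_1$ is
$Z$-stable, and by Corollary~\ref{second} it contains a root element.
A second application of Lemma~\ref{triple} gives a $Z$-stable special
subalgebra $\fa_2$ commuting with $\fa_1$. Define $k$-subspaces of $A$ by
$$
K_i=k\oplus(\fa_i\cap\fh),\qquad i=1,2.
$$
\end{ntt}

\begin{ntt}\label{step2}
By \ref{special} there is an extension $k'/k$ of degree dividing $8$ which
splits $\fa_1$ and $\fa_2$ and contains the cube roots of unity. We mark
objects over $k'$ with a prime. Note that $A'$ is a division algebra.
Let $\sigma$ be a generator of $Z(k')$.

By Lemma~\ref{four} we have a subalgebra
$$
\fa_1'\oplus\fa_2'\oplus\fa_3'\oplus\fa_4'\subset\fg',
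\qquad \fa_i'\cong\fsl_3(k').
$$
The element $\sigma$ preserves $\fa_1'$, $\fa_2'$ and their centralizer
$\fa_3'\oplus\fa_4'$. Since its order is odd, it preserves each $\fa_i'$ and
acts on it as conjugation by a matrix $g_i\in\GL_3(k')$ whose cube is a
scalar $c_i$.

The matrix $g_i$ has no eigenvector over $k'$. Indeed, the stabilizer of an
eigenline would give a non-reductive connected subgroup of $G'$ normalized
by $Z$, contrary to Lemma~\ref{reductive}. Hence for any $v\neq0$ the
vectors $v$, $g_iv$, $g_i^2v$ form a basis. In this basis
\begin{equation}\label{monomial}
g_i=E_{21}+E_{32}+c_iE_{13},\qquad g_i^2=E_{31}+c_iE_{12}+c_iE_{23}.
\end{equation}
Let $T_i\subset G'$ be the split torus whose Lie algebra consists of the
diagonal matrices of $\fa_i'$. Then $T=T_1T_2T_3T_4$ is a split maximal
torus of $G'$. It is normalized by $\sigma$, which permutes the diagonal
entries in each $\fa_i'$ cyclically. Therefore on the character lattice
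$\Lambda$ of $T$ we have
\begin{equation}\label{elliptic}
1+\sigma+\sigma^2=0.
\end{equation}
\end{ntt}

\begin{ntt}\label{step3}
The lattice computation that follows is well known in the study of elliptic
elements of Weyl groups (cf.\ \cite{Re11}).
By \eqref{elliptic}, $\Lambda$ is a free module of rank $4$ over the ring of
Eisenstein integers. Hence
$$
\bar\Lambda=\Lambda/(1-\sigma)\Lambda\cong(\zz/3)^4.
$$
This is the character group of $F=T^\sigma=T\cap H'$.

The lattice $\Lambda$ is the root lattice of $\tE_8$. We normalize the
scalar product so that roots have square length $2$, which is then the
minimum on nonzero vectors. By \eqref{elliptic} we have
$2(\mu,\sigma\mu)=-(\mu,\mu)$, so $(1-\sigma)\mu$ has square length
$3(\mu,\mu)$. Consequently, no root lies in $(1-\sigma)\Lambda$.
This means that the space of $F$-fixed vectors in $\fg'$ is the Lie algebra
$\ft$ of $T$. Using \eqref{elliptic} once more, we obtain
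\begin{equation}\label{nofixed}
(\fh')^F=\ft^\sigma=0.
\end{equation}
\end{ntt}

\begin{ntt}\label{step4}
Through $H'\to\PGL_1(A')$ the group $F$ acts on $A'$ by algebra
automorphisms. This gives a grading
$$
A'=\bigoplus_{\chi\in\bar\Lambda}A'_\chi,
$$
and $A'_0=k'$ by \eqref{nofixed}. As $A'$ is a division algebra, each
$A'_\chi$ has dimension at most $1$. Since $\dim A'=81=|\bar\Lambda|$, each
has dimension exactly $1$.

Choose generators $u_\chi\in A'_\chi$. The formula
$u_\chi u_\psi=e(\chi,\psi)\,u_\psi u_\chi$ defines an alternating
bimultiplicative form $e\colon\bar\Lambda\times\bar\Lambda\to\mu_3$. It is
non-degenerate because $A'$ is central.
\end{ntt}

\begin{lem}\label{separate}
The spaces $K_1$ and $K_2$ are cubic subfields of $A$. There is a
decomposition $A'=B_1\otimes_{k'}B_2$ into algebras of degree $3$ such that
$K_i'\subset B_i$ for $i=1,2$.
\end{lem}

\begin{proof}
The intersection $\fa_i'\cap\fh'$ is the centralizer of $g_i$ in
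$\fsl_3(k')$, so it is spanned by the two matrices \eqref{monomial}.
The first is a sum of root vectors for three roots of $T$ forming a
$\sigma$-orbit. These roots have the same class $\chi_i\in\bar\Lambda$,
which is nonzero by \ref{step3}. The second matrix involves the opposite
roots. Therefore
$$
K_i'=A'_0\oplus A'_{\chi_i}\oplus A'_{-\chi_i}=k'[u_{\chi_i}].
$$
Thus $K_i'$ is a commutative subalgebra of dimension $3$, and hence so is
$K_i$. It is a field because $A$ is a division algebra.

Since $\fa_1\cap\fa_2=0$, the classes $\chi_1$ and $\chi_2$ are linearly
independent. Since $[\fa_1,\fa_2]=0$, we have $e(\chi_1,\chi_2)=1$. We can
therefore extend them to a symplectic basis $\chi_1,\psi_1,\chi_2,\psi_2$ of
$\bar\Lambda$. Let $B_i$ be the subalgebra generated by $u_{\chi_i}$ and
$u_{\psi_i}$. Then $B_1$ and $B_2$ are commuting symbol algebras of
degree $3$, and $A'=B_1\otimes B_2$ by dimension.
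\end{proof}

\begin{ntt}\label{step5}
Put $\beta_i=\cores_{k'/k}[B_i]\in\Br(k)$. The field $K_i'=K_i\otimes_kk'$
splits $B_i$, so
$$
(\beta_i)_{K_i}=\cores_{K_i'/K_i}\,[B_i\otimes_{k'}K_i']=0.
$$
On the other hand, $\beta_1+\beta_2=[k':k]\cdot[A]=\pm[A]$, because $A$ has
exponent $3$. Hence $[A]$ is a sum of two classes, each split by a cubic
extension of $k$. Represent them by algebras $A_1$ and $A_2$ of degree $3$.
Then $A$ and $A_1\otimes A_2$ are Brauer equivalent and have the same
degree, so they are isomorphic. This proves the theorem in
characteristic $0$.
\end{ntt}

\begin{ntt}\label{charp}
Now let $k$ have positive characteristic. Let $R$ be a complete discrete
valuation ring with residue field $k$, uniformizer $\pi$ and fraction field
$E$ of characteristic $0$. The groups $H_0\subset G_0$ are defined and
smooth over $R$, so by Hensel's lemma their torsors over $R$ and over $k$
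correspond bijectively. Thus $\xi$ extends to a class in $H^1(R,H_0)$ with
trivial image in $H^1(R,G_0)$. Let $\mathcal{A}$ be the associated Azumaya
$R$-algebra; its reduction is $A$.

By the case already proved, $\mathcal{A}_E=C_1\otimes C_2$ with $C_i$ of
degree $3$. Since $3$ is invertible in $k$, the algebras $C_i$ become
unramified over $E(\sqrt[3]{\pi})$, whose residue field is again $k$. An
unramified Brauer class over a complete field has the same index as its
reduction. So $[A]$ is a sum of two classes of index dividing $3$, and we
conclude as in \ref{step5}. \qed
\end{ntt}

Recall that by Wedderburn's theorem every division algebra of degree $3$ is
cyclic.

\begin{proof}[Proof of Theorem \ref{cdtwo}]
Let $A$ be the given algebra, and let $\xi$ be a lift of $A$. By the
Merkurjev--Suslin theorem \cite{MS82}, the class of $A$ over $k(\mu_3)$ is a
sum of classes of symbol algebras of degree $3$. Hence there is a tower
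$$
k=k_0\subset k_1\subset\dots\subset k_n
$$
of cyclic extensions of degree $2$ or $3$ such that $k_n$ splits $A$.
By Lemma~\ref{generic} the image of $\xi$ in $H^1(k_n,G_0)$ is trivial.
Each $k_j$ is perfect of cohomological dimension at most $2$. Applying
\ref{gille} to the steps of the tower, starting from the top, we find that
$G_\xi$ is split over $k$. Now use Theorem~\ref{split}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Assume (i), and let $\xi$ be a lift of $A$. By Lemma~\ref{generic} the class
$r(\xi)$ vanishes over $k(X)$. By \ref{peyre} it equals $(\lambda)\cup[A]$
for some $\lambda\in k^\times$. Lemma~\ref{twist} shows that the lift
$\eta=\lambda^{-\varepsilon}\cdot\xi$ has $r(\eta)=0$. By \ref{chernousov}
the group $G_\eta$ splits over an extension $L/k$ of degree prime to $3$.
Theorem~\ref{split}, applied over $L$, gives (ii).

The converse is Karpenko's. Assume (ii). Then $A_L$ is a decomposable
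division algebra of exponent $3$, so $\CH^2(X_L)$ is torsion free by
\ref{karpenko}. By transfer, the torsion subgroup of $\CH^2(X)$ is killed by
$[L:k]$. It is also killed by $9$, since $X$ becomes a projective space over
a maximal subfield of $A$. Hence it is zero.
\end{proof}

\begin{rem}
The extension $L$ in Theorem~\ref{criterion} enters only through
\ref{chernousov}. One can therefore take $L=k$ whenever the Rost invariant
of $G_0$ has trivial kernel over $k$. We do not prove that this is possible
in general.
\end{rem}

\begin{rem}\label{exist}
Algebras as in Theorem~\ref{cdtwo} exist, by a construction going back to
A.~Merkurjev \cite{Me91}. Start with any division algebra of degree $9$ and
exponent $3$ in characteristic $0$. Its index does not change over the
function field of a torsor under a semisimple simply connected group
\cite{MPW98}. Iterating such extensions, one obtains a field over which all
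these torsors are trivial and the algebra is still a division algebra. All
reduced norm maps over the finite extensions of this field are surjective,
so its cohomological dimension is at most $2$ by Suslin's criterion
\cite[Thm.~24.8]{Su85}.
\end{rem}

\begin{thebibliography}{MPW98}

\bibitem[ART79]{ART79}
S.~A.~Amitsur, L.~H.~Rowen, J.-P.~Tignol.
Division algebras of degree 4 and 8 with involution.
\emph{Israel J. Math.} 33 (1979), 133--148.

\bibitem[ABGV]{ABGV}
A.~Auel, E.~Brussel, S.~Garibaldi, U.~Vishne.
Open problems on central simple algebras.
\emph{Transform. Groups} 16 (2011), 219--264.

\bibitem[Ba14]{Ba14}
D.~Barry.
Decomposable and indecomposable algebras of degree 8 and exponent 2
(with an appendix by A.~S.~Merkurjev).
\emph{Math. Z.} 276 (2014), 1113--1132.

\bibitem[BV26]{BV26}
P.~Belmans, M.~Van den Bergh.
Division algebras of degree 5 are cyclic.
Preprint, arXiv:2612.05994 (2026).

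\bibitem[BT71]{BT71}
A.~Borel, J.~Tits.
\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs~I.
\emph{Invent. Math.} 12 (1971), 95--104.

\bibitem[Ch10]{Ch10}
V.~Chernousov.
On the kernel of the Rost invariant for $E_8$ modulo 3.
In \emph{Quadratic forms, linear algebraic groups, and cohomology},
Dev. Math. 18, Springer, 2010, 199--214.

\bibitem[CSUW]{CSUW}
A.~M.~Cohen, A.~Steinbach, R.~Ushirobira, D.~Wales.
Lie algebras generated by extremal elements.
\emph{J. Algebra} 236 (2001), 122--154.

\bibitem[Ga09]{Ga09}
S.~Garibaldi.
Orthogonal involutions on algebras of degree 16 and the Killing form of
$E_8$ (with an appendix by K.~Zainoulline).
\emph{Contemp. Math.} 493 (2009), 131--162.

\bibitem[GMS]{GMS}
S.~Garibaldi, A.~Merkurjev, J.-P.~Serre.
\emph{Cohomological invariants in Galois cohomology}.
Univ. Lecture Ser. 28, Amer. Math. Soc., 2003.

\bibitem[Gi00]{Gi00}
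P.~Gille.
Invariants cohomologiques de Rost en caract\'eristique positive.
\emph{K-Theory} 21 (2000), 57--100.

\bibitem[Gi01]{Gi01}
P.~Gille.
Cohomologie galoisienne des groupes quasi-d\'eploy\'es sur des corps de
dimension cohomologique $\leq2$.
\emph{Compositio Math.} 125 (2001), 283--325.

\bibitem[Gi02]{Gi02}
P.~Gille.
Alg\`ebres simples centrales de degr\'e 5 et $E_8$.
\emph{Canad. Math. Bull.} 45 (2002), 388--398.

\bibitem[Ha66]{Ha66}
G.~Harder.
\"Uber die Galoiskohomologie halbeinfacher Matrizengruppen~II.
\emph{Math. Z.} 92 (1966), 396--415.

\bibitem[Kah90]{Kah90}
B.~Kahn.
Quelques remarques sur le $u$-invariant.
\emph{S\'em. Th\'eor. Nombres Bordeaux} (2) 2 (1990), 155--161.

\bibitem[Kar98]{Kar98}
N.~Karpenko.
Codimension 2 cycles on Severi--Brauer varieties.
\emph{K-Theory} 13 (1998), 305--330.

\bibitem[Me91]{Me91}
A.~Merkurjev.
Simple algebras and quadratic forms.
\emph{Izv. Akad. Nauk SSSR Ser. Mat.} 55 (1991), 218--224.

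\bibitem[MPW98]{MPW98}
A.~Merkurjev, I.~Panin, A.~Wadsworth.
Index reduction formulas for twisted flag varieties~II.
\emph{K-Theory} 14 (1998), 101--196.

\bibitem[MS82]{MS82}
A.~Merkurjev, A.~Suslin.
$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism.
\emph{Izv. Akad. Nauk SSSR Ser. Mat.} 46 (1982), 1011--1046.

\bibitem[Mo56]{Mo56}
G.~D.~Mostow.
Fully reducible subgroups of algebraic groups.
\emph{Amer. J. Math.} 78 (1956), 200--221.

\bibitem[Pe95]{Pe95}
E.~Peyre.
Products of Severi--Brauer varieties and Galois cohomology.
\emph{Proc. Sympos. Pure Math.} 58.2 (1995), 369--401.

\bibitem[Re11]{Re11}
M.~Reeder.
Elliptic centralizers in Weyl groups and their coinvariant representations.
\emph{Represent. Theory} 15 (2011), 63--111.

\bibitem[Su85]{Su85}
A.~Suslin.
Algebraic $K$-theory and the norm-residue homomorphism.
\emph{J. Soviet Math.} 30 (1985), 2556--2611.

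\bibitem[Ti87]{Ti87}
J.-P.~Tignol.
Alg\`ebres ind\'ecomposables d'exposant premier.
\emph{Adv. Math.} 65 (1987), 205--228.

\end{thebibliography}

\end{document}
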